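\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\Er}{\mathcal{E}}

\begin{document}

\title{Critical curves for branching annihilating random walks and for the stirred contact process.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a branching annihilating random walk on $\Z^d$, particles diffuse, split in two at rate $\sigma$ and annihilate in pairs at rate $2\lambda$. The mean field equation predicts survival for every $\sigma>0$. Cardy and T\"auber argued that fluctuations create an absorbing phase in low dimensions, which in the plane ends at a branching rate of about $e^{-4\pi/\lambda}$. We prove that, as $\lambda\to0$, the planar threshold is
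\[
\lambda^{-1}e^{-4\pi/\lambda}
\]
up to constant factors. This confirms the predicted exponential rate and shows that it carries a diverging prefactor. We also obtain the order $\lambda^2$ of the threshold for $d=1$ and, for $d\ge3$, the exact annihilation rate above which weak branching leads to extinction.

The main tool is an effective rate equation in which the branching rate is multiplied by a non-collision probability. It remains accurate over times far longer than the life of a particle. The same idea gives the sharp asymptotic $1+\log N/(2\pi N)$ for the critical value of the planar contact process with stirring at rate $N$.
\end{abstract}

\section{Introduction}
\subsection{Statement of the main results.}

Consider finitely many particles on $\Z^d$, with any number allowed at a site. Each particle jumps to each neighbouring site at rate one and splits in two at rate $\sigma$. Each unordered pair at a common site annihilates at rate $2\lambda$. The system \emph{survives} if, started from one particle, it has a positive probability of never becoming empty. It \emph{dies out} if it becomes empty almost surely from every finite initial state.

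The rate equation $\dot\rho=\sigma\rho-2\lambda\rho^2$ suggests that the system always survives. However, a parent and its child may annihilate each other, so that branching also acts as a source of deaths. Using field theory, Cardy and T\"auber \cite{CT} predicted extinction below a threshold
\begin{equation}\label{CTlaw}
\sigma_c\approx\lambda^2\quad(d=1),\qquad\qquad \sigma_c\approx e^{-4\pi/\lambda}\quad(d=2).
\end{equation}
Canet, Chat\'e and Delamotte \cite{CCD} later found, by non-perturbative renormalisation and by simulation, that an absorbing phase also exists for $d\geq3$ once $\lambda$ is large enough. We write $p_t(x)$ for the transition probabilities of one walk started at the origin. Our main result establishes this phase diagram.

\begin{Theorem}\label{T1}
There are constants $C_0,\lambda_0>0$ for which the following hold.
\begin{itemize}
\item[(a)] Let $d=1$ and $\lambda\le\lambda_0$. The system dies out if $\sigma\le\lambda^2/C_0$ and survives if $C_0\lambda^2\le\sigma\le1$.
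\item[(b)] Let $d=2$. For every $\lambda>0$ the system dies out when $\sigma$ is small enough. For $\lambda\le\lambda_0$ it
\[
\mbox{dies out if }\ \sigma\le \frac{e^{-4\pi/\lambda}}{C_0\lambda},\qquad
\mbox{survives if }\ \frac{C_0\,e^{-4\pi/\lambda}}{\lambda}\le\sigma\le1 .
\]
\item[(c)] Let $d\ge3$ and $\lambda_d=\left(\int_0^\infty p_t(0)\,dt\right)^{-1}$. If $\lambda<\lambda_d$ the system survives for all small $\sigma>0$. If $\lambda>\lambda_d$ it dies out for all small $\sigma>0$.
\end{itemize}
\end{Theorem}

A thinning relation of Athreya and Swart \cite{AS2} reduces the problem to a monotone model, the \emph{branching coalescing system}. Here particles jump as before, split at rate $b$ and die at rate $\delta$, and each unordered pair at a site merges into one particle at rate $2c$. Let $\delta_c(b,c)$ be the supremum of the death rates at which this system survives. For independent walks $X,X'$ started at the origin, put
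\begin{equation}\label{gamma}
J_{[u,v]}=2c\int_u^v\I(X_s=X'_s)\,ds,\qquad \gamma(t)=\E\big[e^{-J_{[0,t]}}\big].
\end{equation}
Thus $\gamma(t)$ is the probability that two such walks have not merged by time $t$. The relevant time scale turns out to be
\begin{equation}\label{Tdef}
T=(bc)^{-2/3}\ \ (d=1),\qquad T=(bc)^{-1}\ \ (d=2),\qquad T=(bc)^{-4/3}\ \ (d\ge3).
\end{equation}

\begin{Theorem}\label{T2}
There are $C,\epsilon_0>0$, depending only on $d$, so that
\[
|\delta_c(b,c)-b\gamma(T)|\le \frac{C}{T}\qquad\mbox{whenever } b,c>0 \mbox{ and } bc\le\epsilon_0 .
\]
\end{Theorem}

Our last result concerns the contact process with stirring on $\Z^2$. Each site holds at most one particle. A particle dies at rate one and sends an offspring to each vacant neighbour at rate $\beta/4$. The contents of each pair of neighbouring sites are exchanged at rate $N$. Let $\beta_c(N)$ be the critical value for survival.

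\begin{Theorem}\label{T3}
As $N\to\infty$,
\[
\beta_c(N)=1+\big(1+o(1)\big)\,\frac{\log N}{2\pi N}.
\]
\end{Theorem}

\noindent
{\bf Paper organisation.} Section \ref{disc} compares these statements with earlier work and Section \ref{sketch} explains the mechanism behind them. The proofs are in Section \ref{details}.

\subsection{Discussion and related results.}\label{disc}

Bramson and Gray \cite{BG} proved that a one dimensional model with instantaneous annihilation has both an active and an absorbing phase. Thinning relations between annihilating and coalescing models go back to Sudbury and Lloyd \cite{SL}. The version for finite reaction rates is in \cite{AS2}, which builds on \cite{AS1}. Survival and spreading for a long range, discrete time model are treated in \cite{BCC}. We know of no earlier proof of the planar law in (\ref{CTlaw}), even on the logarithmic scale.

The closest rigorous work is that of Durrett, Liggett and Zhang \cite{DLZ} on the contact process with fast voting. Its dual is a branching system with instantaneous coalescence, and they find the leading order of the critical value for $d\ge2$. Their answer already has the form ``birth rate times non-collision probability equals death rate''. Part (c) of Theorem \ref{T1} is an analogue of their result for finite reaction rates. The value $\lambda_d$ was computed non-rigorously by Benitez and Wschebor \cite{BW}.

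The main new feature of Theorem \ref{T2} is its error term. A particle lives for a time of order $1/\sigma$. Evaluating $\gamma$ at that time leads to the pure exponential in (\ref{CTlaw}). In the plane, however, collisions between more distant relatives continue to matter up to the time $1/(\sigma\lambda)$, and they produce the prefactor $\lambda^{-1}$. One must therefore follow an unbounded number of generations, during which the dominating branching random walk grows by a factor exponential in $1/\lambda$. Collisions between distant relatives also cause the logarithmic correction found by Durrett and Perkins \cite{DP} for the planar long range contact process.

For the stirred contact process, Durrett and Neuhauser \cite{DN} showed that $\beta_c(N)\to1$. Konno \cite{Ko} found the order of $\beta_c(N)-1$, which is $N^{-1}\log N$ in the plane. For $d\ge3$ the sharp constant follows from the work of Katori \cite{Ka} and of Berezin and Mytnik \cite{BM}. For $d=2$, Levit and Valesin \cite{LV} proved a lower bound with the constant $1/(4\pi)$, and to our knowledge the limit has remained open. Theorem \ref{T3} shows that it is twice their bound.

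Our method comes from Lukins, Tribe and Zaboronski \cite{LTZ}, who carried the approach of van den Berg and Kesten \cite{BK} to coalescing walks in the plane. They close the equation for the density by looking back to an intermediate time and factoring out a non-collision probability. Lemma \ref{cov} below plays the part of their factorisation estimate. Their system has no branching, and they rely on its negative correlations. These fail here, and we replace them by a bootstrap over dyadic time scales.

Some questions are left open. We do not prove that survival is monotone in $\sigma$, so Theorem \ref{T1} brackets the transition without showing that it occurs at a single point. We do not identify the constant in front of $\lambda^{-1}e^{-4\pi/\lambda}$. The exponent $4/3$ in (\ref{Tdef}) is chosen for convenience and is not meant to be optimal.

\subsection{Sketch of the main arguments.}\label{sketch}

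\noindent
{\bf Effective rate equation for the mean.}
Start the branching coalescing system $\xi$ from one particle at the origin. Let $\tau_t(x)=\E[\xi_t(x)]$ and $m(t)=\sum_x\tau_t(x)$. Run the true dynamics up to a time $s$, and only motion and coalescence during $[s,t]$. Then differentiate in $s$.

A death at time $s$ is felt at time $t$ only if the victim would have avoided the rest of the population. A birth is felt only if the child avoids both its parent and the rest of the population. Collisions with the parent mostly happen early and collisions with the rest mostly happen late, so the two are nearly independent. This gives
\begin{equation}\label{ERE}
\tau_t=p_t+\int_0^t\big(b\gamma(t-s)-\delta\big)\,\tau_s*p_{t-s}\,ds+\Er(t).
\end{equation}
The error is controlled by the pair correlation, for which an upper bound of the right order suffices. That bound follows from control of $\tau$ at earlier times, and so the argument closes.

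\noindent
{\bf Application to the critical curve.}
For $t$ a small multiple of $T$, equation (\ref{ERE}) gives $\tau_t\approx e^{\mu t}p_t$ with $\mu=b\gamma(T)-\delta$. If $\mu T$ is large and negative then $m(t)<1$, which forces extinction. If $\mu T$ is large and positive, a well spread group of about $bt$ particles reproduces itself in the neighbouring boxes. Comparison with oriented percolation then gives survival.

For Theorem \ref{T1} we take $(b,c,\delta)=(2\sigma,\lambda,\sigma)$. In the plane the critical condition becomes
\[
\Big(1+\frac{\lambda}{4\pi}\log\frac1{\sigma\lambda}\Big)^{-1}=\frac12+O(\lambda).
\]

\noindent
{\bf Application to stirring.}
A birth is lost when it lands on a relative. Pairs created $u$ stirring times ago contribute to this loss with weight $du/u$. This continues up to $u\approx N^2$, although a particle lives only until $u\approx N$. The factor $\log N^2$ in place of $\log N$ explains the doubling of the constant.

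\section{Details.}\label{details}

Section \ref{s21} justifies (\ref{ERE}). Theorems \ref{T2}, \ref{T1} and \ref{T3} are proved in Sections \ref{s22}, \ref{s23} and \ref{s24} respectively.

\noindent
{\bf Notation.}
The norms $\|\cdot\|_1,\|\cdot\|_\infty$ and the pairing $\langle\cdot,\cdot\rangle$ refer to counting measure. The running constant $C$ may depend on $d$ and on the parameter $K$ below, but never on $b,c,\delta$. With $q(t)=(1+t)^{-d/2}$, we use the standard bounds
\[
\|p_t\|_\infty\le Cq(t),\qquad \|p_t(\cdot-z)-p_t\|_1\le C|z|\,t^{-1/2}.
\]
In Sections \ref{s21} and \ref{s22} the definition (\ref{Tdef}) is used mainly through the inequality
\begin{equation}\label{H}
bc\,q(u)\le T^{-3/4}u^{-5/4}\qquad\mbox{for } 0<u\le T,
\end{equation}
which holds in each of the three cases. Put $w(u)=T^{-3/4}u^{-1/4}$, so that $\int_0^tw=\frac43(t/T)^{3/4}$. If $\xi_t$, started from one particle, has its particles at $x_1,x_2,\ldots$, then its pair correlation is
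\[
R_t(z)=\E\Big[\sum_{i\ne j}\I(x_j-x_i=z)\Big].
\]

\noindent
{\bf Genealogy.}
When two particles merge, we let the ancestral lines of both continue along the merged particle. The descendants of any chosen set of particles then form a copy of the system, because merging with an outsider changes neither their number nor their positions. In the same way, the particles reached by a line that stays in a set $U$ form a copy of the system killed outside $U$. Placing extra deaths on the lines shows that survival is monotone in $\delta$. Each line jumps as a random walk, splits at rate $b$ and ends at rate $\delta$. Hence the expected number of lines of duration $s$, from one particle, whose trajectory lies in a given set is $e^{(b-\delta)s}$ times the random walk probability of that set.

\subsection{The effective rate equation}\label{s21}

Throughout, $\mu=b\gamma(T)-\delta$.

\begin{Proposition}\label{main}
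For each $K\ge1$ there is $\epsilon_K\in(0,1)$, depending only on $d$ and $K$, with the following property. If $t\le\epsilon_KT$ and $|\mu|t\le K$, then
\begin{equation}\label{L1}
\|\tau_s-e^{\mu s}p_s\|_1\le(s/T)^{1/2}\qquad\mbox{for } s\le t,
\end{equation}
and for all $0<s,u\le t$
\begin{equation}\label{apriori}
\|\tau_s\|_\infty\le Cq(s),\qquad \|R_s\|_1\le Cbs,\qquad c\|R_s*p_u\|_\infty+c\|R_s*\tau_u\|_\infty\le Cw(u).
\end{equation}
\end{Proposition}

We need two lemmas, whose proofs are at the end of this subsection. The first is a quantitative form of the subadditivity in \cite{AS1}.

\begin{Lemma}\label{ghost}
The system $\xi$ started from particles at $x_1,\ldots,x_n$ can be coupled with independent systems $\xi^{(i)}$, each started from one particle at $x_i$, so that $\xi_t\le\sum_i\xi^{(i)}_t$ and
\[
\E\Big[\sum_i\|\xi^{(i)}_t\|_1-\|\xi_t\|_1\Big]\le c\sum_{i\ne j}\int_0^t(\tau_s*\tau_s)(x_i-x_j)\,m(t-s)\,ds .
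\]
The same holds, with the same right hand side, if all the systems are killed outside a set $U$.
\end{Lemma}

\begin{Lemma}\label{cov}
Let $0<u\le r\le T$. Then $b\,\E[J_{[u,T]}]\le Cw(u)$. If $\Phi$ is a function of $(X'_v:u\le v\le r)$ with $|\Phi|\le1$, then
\[
b\,\Big|\E\big[\Phi\,\big(e^{-J_{[0,r]}}-\gamma(r)\big)\big]\Big|\le Cw(u).
\]
\end{Lemma}

Lemma \ref{ghost}, the Markov property and the symmetry of $\tau_s$ give
\begin{equation}\label{sub}
\tau_{s+u}\le\tau_s*\tau_u,\qquad R_{2s}\le R_s*\tau_s*\tau_s+m(s)R_s .
\end{equation}
The two terms in the second bound count pairs with different ancestors at time $s$ and pairs with the same ancestor. The first claim of Lemma \ref{cov} gives
\begin{equation}\label{rate}
|b\gamma(r)-\delta-\mu|\le Cw(r)\qquad\mbox{for } 0<r\le T.
\end{equation}
To prove the proposition we assume (\ref{L1}) for a given $t$, deduce (\ref{apriori}), and then improve (\ref{L1}).

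\noindent
{\bf Step 1. The bounds (\ref{apriori}).}
By (\ref{L1}), $m(s)\le\exp(|\mu|s+(s/T)^{1/2})$ for $s\le t$. Writing $s_j=2^{-j}s$, we therefore have
\begin{equation}\label{prod}
\prod_{j\ge0}\max\{1,m(s_j)\}\le C .
\end{equation}
For $s\le1$ the bound on $\|\tau_s\|_\infty$ follows from $m(s)\le C$. For $2s\le t$, apply (\ref{L1}) to one factor in $\tau_{2s}\le\tau_s*\tau_s$ to get
\[
\|\tau_{2s}\|_\infty\le Cq(s)+\epsilon_K^{1/2}\|\tau_s\|_\infty .
\]
Since $q(s)\le2^{d/2}q(2s)$, induction gives the first bound in (\ref{apriori}) provided $\epsilon_K\le2^{-d-2}$. The constant does not depend on $\epsilon_K$.

Next, (\ref{sub}) gives $\|R_{2s}\|_1\le2\max\{1,m(s)\}^2\|R_s\|_1$. Since $\|R_s\|_1=2bs+o(s)$ as $s\to0$, the second bound follows from (\ref{prod}). Iterating (\ref{sub}) also gives
\[
R_s\le C\sum_{j\ge1}R_{s_j}*\tau_{s_j}*\tau_{s_j}.
\]
Let $\nu$ be either $p_u$ or $\tau_u$. Then $\|\tau_{s_j}*\nu\|_\infty\le Cq(s_j\vee u)$, and by (\ref{H})
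\[
c\|R_s*\nu\|_\infty\le C\sum_{j\ge1}bc\,s_j\,q(s_j\vee u)\le CT^{-3/4}\sum_{j\ge1}s_j(s_j\vee u)^{-5/4}\le Cw(u).
\]

\noindent
{\bf Step 2. An exact identity.}
Fix $\varphi$ with $|\varphi|\le1$. Let $F_r(A)$ be the expectation of $\langle\xi_r,\varphi\rangle$ for the pure coalescing system ($b=\delta=0$) started from the configuration $A$. Differentiating $\E[F_{t-s}(\xi_s)]$ in $s$ leaves only the births and deaths:
\begin{equation}\label{duh}
\langle\tau_t,\varphi\rangle=\langle p_t,\varphi\rangle+\int_0^t\E\Big[\sum_i(bB_i-\delta D_i)\Big]ds .
\end{equation}
Here $r=t-s$ and the sum is over the particles $x_i$ of $\xi_s$. The term $B_i$ is the increase in $F_r$ when particle $i$ is duplicated, and $D_i$ is the decrease when it is removed.

Let $O^i$ be the pure coalescing system started from the particles other than $i$. A further particle can be added to such a system as an independent walk, which is deleted at rate $2c$ times the number of particles at its site. Take $X,X'$ as in (\ref{gamma}), independent of everything else, and put
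\[
I^i_{[u,r]}=2c\int_u^rO^i_v(x_i+X'_v)\,dv .
\]
Then, with expectations taken conditionally on $\xi_s$,
\[
D_i=\E\big[\varphi(x_i+X'_r)e^{-I^i_{[0,r]}}\big],\qquad
B_i=\E\big[\varphi(x_i+X'_r)e^{-I^i_{[0,r]}}e^{-J_{[0,r\wedge\theta_i]}}\big].
\]
The time $\theta_i$ is the deletion time of the parent, which follows $x_i+X$ and is deleted at rate $2cO^i_u(x_i+X_u)$. Let $\tilde B_i$ be $B_i$ with $\theta_i$ replaced by $\infty$. The integrand in (\ref{duh}) equals
\[
(b\gamma(r)-\delta)\langle\tau_s*p_r,\varphi\rangle+\Er_1+\Er_2+\Er_3,
\]
where
\begin{align*}
\Er_1&=(b\gamma(r)-\delta)\Big(\E\Big[\sum_iD_i\Big]-\langle\tau_s*p_r,\varphi\rangle\Big),\\
\Er_2&=b\,\E\Big[\sum_i(B_i-\tilde B_i)\Big],\qquad
\Er_3=b\,\E\Big[\sum_i(\tilde B_i-\gamma(r)D_i)\Big].
\end{align*}

\noindent
{\bf Step 3. The three errors.}
The system $O^i$ is dominated by independent walks. So by Step 1, for every $z$ and $u\le t$,
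\begin{equation}\label{env}
2c\,\E\Big[\sum_iO^i_u(x_i+z)\Big]\le2c\,(R_s*p_u)(z)\le Cw(u).
\end{equation}
Using $1-e^{-I}\le I$ and (\ref{rate}), we get
\[
|\Er_1|\le C\big(|\mu|+w(r)\big)\int_0^rw(u)\,du .
\]
Next, $|B_i-\tilde B_i|\le\E[J_{[\theta_i,r]};\theta_i<r]$. Bound the density of $\theta_i$ by its hazard rate, and condition on $X,X'$. Then (\ref{env}) and Lemma \ref{cov} give
\[
|\Er_2|\le C\int_0^rw(u)\,b\,\E[J_{[u,r]}]\,du\le C\int_0^rw(u)^2\,du .
\]
For $\Er_3$ we decompose according to the \emph{last} encounter with $O^i$:
\[
e^{-I^i_{[0,r]}}=1-\int_0^r2c\,O^i_u(x_i+X'_u)\,e^{-I^i_{[u,r]}}\,du .
\]
Multiply by $\varphi(x_i+X'_r)$, sum over $i$, and average over $\xi_s$ and the $O^i$. The term $1$ produces a function of $X'_r$ that is bounded by $m(s)$. The integrand produces a function of $(X'_v:u\le v\le r)$ alone, which is bounded by $Cw(u)$ because of (\ref{env}). Applying Lemma \ref{cov} to each of these gives
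\[
|\Er_3|\le Cw(r)+C\int_0^rw(u)^2\,du .
\]
Now $\int_0^rw^2=2T^{-3/2}r^{1/2}$. Integrating over $s$ and taking the supremum over $\varphi$ proves (\ref{ERE}) with $\|\Er(t)\|_1\le C(t/T)^{3/4}$. The same applies at all earlier times.

\noindent
{\bf Step 4. Closing the argument.}
By (\ref{rate}), replacing $b\gamma(t-s)-\delta$ by $\mu$ in (\ref{ERE}) costs a further $C(t/T)^{3/4}$. The function $e^{\mu t}p_t$ solves the resulting equation with no error term. Gronwall's inequality therefore gives
\[
\|\tau_s-e^{\mu s}p_s\|_1\le C(s/T)^{3/4}\le\tfrac12(s/T)^{1/2}\qquad\mbox{for } s\le t,
\]
once $\epsilon_K$ is small enough. The left hand side is continuous in $s$ and is $O(s)$ as $s\to0$. So (\ref{L1}) holds on some initial interval, and it cannot first fail inside the stated range. This proves Proposition \ref{main}. \qed

\noindent
{\bf Proof of Lemma \ref{ghost}.}
Run the independent systems $\xi^{(i)}$ and label each particle as real or ghost. The initial particles are real, and offspring inherit their parent's label. A particle formed by a merger within one system is real if either of the two was real. In addition, when two real particles from different systems share a site, the one with the larger index becomes a ghost at rate $2c$.

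The real particles evolve as $\xi$, and the labels do not affect the systems $\xi^{(i)}$. Every ghost at time $t$ descends, within its own system, from a relabelled particle. The mean rate of relabelling at time $s$ is at most $c\sum_{i\ne j}(\tau_s*\tau_s)(x_i-x_j)$. Each relabelled particle has $m(t-s)$ descendants on average. Killing can only reduce these means. \qed

\noindent
{\bf Proof of Lemma \ref{cov}.}
We have $\E[J_{[u,T]}]=2c\int_u^Tp_{2v}(0)\,dv$, so the first claim follows from (\ref{H}). For the second, replacing $e^{-J_{[0,r]}}-\gamma(r)$ by $e^{-J_{[0,u]}}-\gamma(u)$ costs at most $2\E[J_{[u,r]}]$. By the Markov property at time $u$, it remains to show that
\[
b\,\|\gamma_u-\gamma(u)p_u\|_1\le Cw(u),\qquad\mbox{where }\gamma_u(z)=\E\big[e^{-J_{[0,u]}};X'_u=z\big].
\]
Put $\nu_v(z)=2c\,\E[e^{-J_{[0,v]}};X_v=X'_v=z]$, which is at most $2c\,p_v(z)^2$. Decomposing at the time of merging gives $p_u-\gamma_u=\int_0^u\nu_v*p_{u-v}\,dv$. Hence
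\[
\gamma(u)p_u-\gamma_u=\int_0^u\big(\nu_v-\|\nu_v\|_1\,p_v\big)*p_{u-v}\,dv .
\]
The signed measure in brackets has total mass zero, and its first absolute moment is at most $Cc\,q(v)v^{1/2}$. So by (\ref{H})
\[
b\,\|\gamma_u-\gamma(u)p_u\|_1\le CT^{-3/4}\int_0^uv^{-3/4}(u-v)^{-1/2}\,dv\le Cw(u).\qquad\qed
\]

\subsection{The critical death rate}\label{s22}

We prove Theorem \ref{T2}. For extinction take $K=1$, $t=\min\{\epsilon_1,\frac14\}T$ and $\delta=b\gamma(T)+1/t$. Then (\ref{L1}) gives $m(t)\le e^{-1}+\frac12<1$. By (\ref{sub}), $m(kt)\le m(t)^k\to0$. Hence $\delta_c\le b\gamma(T)+C/T$.

For survival we use a block construction in the following form.

\begin{Lemma}\label{perc}
There is an absolute constant $\eta_0>0$ with the following property. Let $M\ge1$ be an integer, and let the sites $(i,k)$ with $k\ge0$ and $i+k$ even be open or closed. Suppose that, conditionally on the earlier levels, any $n$ sites of level $k$ with mutual distances greater than $2M$ are all closed with probability at most $\eta_0^{(2M+1)n}$. Then with positive probability $(0,0)$ starts an infinite open path with steps $(\pm1,1)$.
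\end{Lemma}

Indeed, any $n$ sites of one level include at least $n/(2M+1)$ sites with such mutual distances. Conditioning level by level, any $n$ sites at all are closed with probability at most $\eta_0^n$. This is the bound required by the contour argument for oriented percolation \cite[Section 10]{Du}.

For $t\ge1$ let $\ell=\lceil t^{1/2}\rceil$, and define the boxes $Q_i=i\ell e_1+\{0,\ldots,\ell-1\}^d$. By the central limit theorem, a walk started anywhere in $Q_0$ lies in each of $Q_{\pm1}$ at time $t$ with probability at least some $a_0(d)>0$. Fix $K\ge1$ with $a_0e^K\ge6$, and set
\[
t=\epsilon T,\qquad \delta=b\gamma(T)-K/t .
\]
We shall choose, in this order, constants $M$, $H$, $\epsilon\le\epsilon_K$ and $\epsilon_0$ that depend only on $d$, and show that the system survives. This gives $\delta_c\ge b\gamma(T)-C/T$.

We may assume $\delta>0$, as otherwise this bound is trivial. Then $bt\ge1$. Taking $\epsilon_0$ small makes $t$ large. By (\ref{H}) it also ensures that
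\[
b-\delta\le K/t+b\,\E[J_{[0,T]}]\le K/t+C(bc+T^{-3/4})\le1 .
\]

\noindent
{\bf Step 1. Confinement to a box.}
Let $\Lambda(s)=\sum_ze^{|z|/\sqrt s}\tau_s(z)$. Counting ancestral lines gives $\Lambda(s)\le C$ for $1\le s\le4$. By (\ref{sub}), $\sum_ze^{|z|/\sqrt s}\tau_{4s}(z)\le\Lambda(s)^4$. So for $4\le 4s\le t$, the Cauchy--Schwarz inequality and (\ref{L1}) give
\[
\Lambda(4s)\le C+\epsilon^{1/4}\big(\Lambda(s)^4+C\big)^{1/2}.
\]
For small $\epsilon$, induction shows that $\Lambda\le C$ on $[1,t]$, with $C$ independent of $\epsilon$.

Choose $j_0$ with $2^{-j_0}t\in[1,2)$, and let $y\ge1$. Call a line \emph{bad} if, for some $j\le j_0$, its increment over one of the $2^j$ dyadic subintervals of $[0,t]$ exceeds $y2^{-j/4}t^{1/2}$. Also call it bad if it moves more than $y2^{-j_0/4}t^{1/2}$ from its starting point within one of the shortest subintervals. A line that is not bad stays within $8yt^{1/2}$ of its origin.

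Apply the Markov property at the two ends of each subinterval, and recall that $m\le C$ on $[0,t]$. Use the bound on $\Lambda$ for the increments, and count lines for the last condition. The expected number of particles at time $t$ that are reached by a bad line is then at most
\[
C\sum_{j\ge0}2^j\exp(-y2^{j/4}).
\]
Fix $y$ so that this is at most $1$. Let $M=\lceil8y\rceil+1$ and $U=[-M\ell,M\ell]^d$. By (\ref{L1}) and the choice of $K$, the system started from one particle in $Q_0$ and killed outside $U$ has on average at least $4$ particles in each of $Q_{\pm1}$ at time $t$.

\noindent
{\bf Step 2. Seeds reproduce.}
For $H\ge1$ let $n=\lceil Hbt\rceil$. Define the \emph{energy} of a collection of particles $x_1,x_2,\ldots$ to be $\sum_{i\ne j}V(x_i-x_j)$, where
\[
V=c\int_0^t\tau_s*\tau_s\,ds,\qquad \|V\|_1\le Cct .
\]
A \emph{seed} in a box is a collection of $n$ particles in that box with energy at most $\epsilon^{1/2}n$. By (\ref{H}),
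\begin{equation}\label{small}
n\,c\,t\,q(t)\le2H\epsilon^{3/4}.
\end{equation}
So $n$ independent uniform points of $Q_0$ have mean energy at most $CH\epsilon^{3/4}n$, and seeds exist when $\epsilon$ is small.

Start from a seed in $Q_0$, kill outside $U$, and use the coupling of Lemma \ref{ghost}. We need three estimates at time $t$.

First, the independent systems together place in each of $Q_{\pm1}$ a number of particles with mean at least $4n$. Its variance is at most $n(\|R_t\|_1+m(t))\le Cn^2/H$. So both numbers are at least $2n$, except with probability $C/H$.

Second, the mean number of ghosts is at most $C\epsilon^{1/2}n$. So there are fewer than $n$ ghosts, except with probability $C\epsilon^{1/2}$.

Third, by (\ref{apriori}) and (\ref{small}), the mean energy of all the particles together is at most
\[
n^2\|V*\tau_t*\tau_t\|_\infty+n\langle R_t,V\rangle\le Cn^2c\,t\,q(t)+Cn\int_0^tw(s)\,ds\le CH\epsilon^{3/4}n .
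\]
So the energy is at most $\epsilon^{1/2}n$, except with probability $CH\epsilon^{1/4}$.

Removing particles lowers the energy. Hence the killed system contains seeds in both $Q_1$ and $Q_{-1}$, except with probability $C(H^{-1}+H\epsilon^{1/4})$. Choose $H$ and then $\epsilon$ so that this is at most $\eta_0^{2M+1}$.

\noindent
{\bf Step 3. Percolation.}
Start the full system from a seed in $Q_0$. For each $(i,k)$ such that $Q_i$ contains a seed at time $kt$, select one such seed. Follow its descendants along lines that stay in $U+i\ell e_1$. Declare $(i,k)$ closed if they fail to include seeds in both $Q_{i\pm1}$ at time $(k+1)t$. All other sites are open.

Subsystems that are confined to disjoint boxes evolve independently given the past, so Lemma \ref{perc} applies. Along an open path from $(0,0)$ every box contains a seed. Thus the system survives from a finite initial state. By Lemma \ref{ghost} it also survives from a single particle. \qed

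\subsection{The annihilating system}\label{s23}

We prove Theorem \ref{T1}. Write $\eta$ for the annihilating system, and let $\xi$ have parameters $(b,c,\delta)=(2\sigma,\lambda,\sigma)$. Let ${\rm Thin}$ denote the operation of keeping each particle independently with probability $\frac12$. The thinning relation of \cite{AS2} states that if $\eta_0$ has the law of ${\rm Thin}(\xi_0)$, then $\eta_t$ has the law of ${\rm Thin}(\xi_t)$ for every $t$. The parameters can be checked by applying the two generators to $\prod_x(1-2u_x)^{\eta(x)}$ and to $\prod_x(1-u_x)^{\xi(x)}$. Both act as
\[
\sum_x\Big[\big(\Delta u_x+\sigma u_x(1-2u_x)\big)\partial_{u_x}+\lambda u_x(1-u_x)\partial^2_{u_x}\Big],
\]
where $\Delta u_x=\sum_{y\sim x}(u_y-u_x)$.

Thinning keeps a whole finite configuration with positive probability, so extinction of $\xi$ implies extinction of $\eta$. It leaves a non-empty configuration non-empty with probability at least $\frac12$, so survival of $\xi$ implies survival of $\eta$. Our task is therefore to compare $\delta_c/b$ with $\frac12$.

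Let $G(t)=\int_0^tp_{2u}(0)\,du$. A last exit decomposition gives
\[
1=\gamma(t)+2c\int_0^tp_{2u}(0)\,\gamma(t-u)\,du .
\]
Use this at the times $t$ and $2t$, together with the monotonicity of $\gamma$, to obtain
\begin{equation}\label{gb}
\frac{1-2c\,(G(2t)-G(t))}{1+2cG(t)}\le\gamma(t)\le\frac1{1+2cG(t)} .
\end{equation}

We also need a crude criterion for extinction. Take $\varphi=1$ in (\ref{duh}). The coalescing system started from $\xi_s$ contains a random walk from $x_i$, so $B_i\le\gamma(t-s)$. Moreover $\sum_iD_i=1$ when $\xi_s$ has a single particle. Hence
\[
m(t)\le1+be^{bt}\int_0^t\gamma(u)\,du-\delta te^{-(b+\delta)t}.
\]
It follows that the system dies out if, for some $\kappa>0$,
\begin{equation}\label{crude}
\frac1t\int_0^t\gamma(u)\,du<\frac12e^{-5\kappa}\qquad\mbox{at } t=\kappa/\sigma .
\end{equation}

\noindent
{\bf Part (a).}
Here $G(t)$ is of order $t^{1/2}$ for $t\ge1$. With $\kappa=1$, the left hand side of (\ref{crude}) is at most $\sigma+C\sigma^{1/2}/\lambda$, which gives the extinction statement. For survival, note that $cT^{1/2}=1/(bT)=(c^2/b)^{1/3}$ and $\gamma(T)\ge1-2cG(T)$. Theorem \ref{T2} then gives $\delta_c/b\ge1-C(\lambda^2/\sigma)^{1/3}$.

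\noindent
{\bf Part (b).}
Now $G(t)=(8\pi)^{-1}\log t+O(1)$ for $t\ge1$. So $\gamma(t)\to0$, and (\ref{crude}) holds for each fixed $\lambda$ when $\sigma$ is small. For $\lambda\le\lambda_0$ and $\sigma\le1$ we have $T=1/(2\sigma\lambda)$ and $1/(bT)=\lambda$. Theorem \ref{T2} and (\ref{gb}) give, uniformly in $\sigma$,
\[
\frac{\delta_c}{b}=\Big(1+\frac\lambda{4\pi}\log T\Big)^{-1}+O(\lambda).
\]
Write $\log T=4\pi/\lambda+y$, so that the main term is $(2+\lambda y/4\pi)^{-1}$. Take $y_0$ large and then $\lambda_0$ small. Then $\delta_c/b<\frac12$ for all $y\ge y_0$, and $\delta_c/b>\frac12$ for all $y\le-y_0$. These are the two assertions, since $\sigma=\frac12e^{-y}\lambda^{-1}e^{-4\pi/\lambda}$.

\noindent
{\bf Part (c).}
As $\sigma\to0$ with $\lambda$ fixed, $1/(bT)=b^{1/3}c^{4/3}\to0$. Theorem \ref{T2} and (\ref{gb}) give $\delta_c/b\to(1+\lambda/\lambda_d)^{-1}$. This limit exceeds $\frac12$ if $\lambda<\lambda_d$ and is less than $\frac12$ if $\lambda>\lambda_d$. \qed

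\subsection{The stirred contact process}\label{s24}

We prove Theorem \ref{T3}. Stirring destroys the independence in Lemma \ref{ghost}, so we work with correlation functions instead. Divide all rates by $N$ and call the resulting process $\zeta$. Fix $a>0$ and put
\[
L=\log N,\quad \beta=1+\frac{aL}N,\quad b=\frac\beta N,\quad g=b-\frac1N=\frac{aL}{N^2},\quad h=\frac{L}{2\pi N^2}.
\]
Survival is monotone in $\beta$. It is therefore enough to prove, for large $N$, extinction when $a<1/(2\pi)$ and survival when $a>1/(2\pi)$. In this subsection constants may depend on $a$, all times are $O(1/g)$, and limits are taken as $N\to\infty$.

Let $\rho_k(x;t)$ be the probability that the distinct sites $x_1,\ldots,x_k$ are occupied. A generator calculation gives
\begin{align}
\partial_t\rho_k={}&\mathcal L_k\rho_k+kg\rho_k+\frac b4\sum_{(i,j):\,x_i\sim x_j}\big(\rho_{k-1}(x\setminus x_i)-2\rho_k(x)\big)\nonumber\\
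&-\frac b4\sum_i\ \sum_{y\sim x_i,\ y\notin x}\rho_{k+1}(x,y).\label{hier}
\end{align}
Here $\mathcal L_k$ generates $k$ labelled particles $X^1,\ldots,X^k$ stirred at rate $\theta=1+b/4$ per edge.

We use Liggett's comparison inequality \cite[Proposition VIII.1.7]{Li}. It says that a bounded symmetric function, positive definite in each pair of variables, has no larger an expectation for stirred particles than for independent walks from the same sites. In particular
\begin{equation}\label{lig}
\E_{x,y}[p_v(X^1_u-X^2_u)]\le p_{v+2\theta u}(x-y),\qquad \PR_{x,y}[X^1_u\sim X^2_u]\le Cp_{1+2\theta u}(x-y).
\end{equation}
We also need, as $s\to\infty$,
\begin{equation}\label{adj}
\Gamma(s):=\int_0^s\PR_{0,e_1}[X^1_u\sim X^2_u]\,du=\big(1+o(1)\big)\frac{\log s}{2\pi}.
\end{equation}
To see this, note that modulo lattice symmetries $X^1-X^2$ is a walk with rate $2\theta$ per edge from which the time spent at the origin has been removed. So $\Gamma(s)$ is at least the mean time that this walk spends next to the origin during $[0,s]$. It is at most the same quantity for $[0,2s]$, plus $s$ times the probability that the walk spends more than $s$ of that interval at the origin. This last term is $O(s^{-1}\log^2s)$, by the second moment of the occupation time. Both means are asymptotic to $4(8\pi)^{-1}\log s$.

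Now drop the negative terms in (\ref{hier}) and use Duhamel's formula with (\ref{lig}). This gives $\|\rho_1(t)\|_\infty\le C\|\rho_1(0)\|_\infty$ and, for $k=2,3,4$,
\begin{equation}\label{supb}
\|\rho_k(t)\|_\infty\le C\|\rho_k(0)\|_\infty+CbL\sup_{u\le t}\|\rho_{k-1}(u)\|_\infty .
\end{equation}

\noindent
{\bf Extinction.}
Start from one particle. The sums $\bar\rho_k(x)=\sum_z\rho_k(x_1+z,\ldots,x_k+z)$ also solve (\ref{hier}), and $m=\bar\rho_1$ is the mean population size. By (\ref{supb}), $\bar\rho_k\le C(bL)^{k-1}$. Since
\[
m'=gm-b\bar\rho_2(0,e_1),
\]
we have $m=1+o(1)$ up to the time $t_1=N^2/L^3$.

In the equation for $\bar\rho_2$, the source at a neighbouring pair is $\frac b2(1+o(1))$. The term containing $\bar\rho_3$ contributes at most $Cb^3L^2t_1\le Cb/L$. So for $t_1/L\le t\le t_1$, by (\ref{adj}),
\[
b\bar\rho_2(0,e_1;t)\ge(1-o(1))\frac{b^2}2\Gamma(t)-\frac{Cb^2}L=(1-o(1))\,h .
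\]
Hence $m(t_1)\le1+t_1(g-h+o(h))$, which is less than $1$ if $a<1/(2\pi)$. By additivity $m$ is submultiplicative, so the process dies out.

\noindent
{\bf Survival.}
Let $a>1/(2\pi)$, $\mu=g-h$ and $t=K/\mu$. Define $\ell$ and $Q_i$ as in Section \ref{s22}. Let $\psi(x)=\psi_0(x/\ell-e_1)$, where $\psi_0$ is a fixed smooth function into $[0,1]$, not identically zero, with support in $(0,1)^2$. Put
\[
\varphi_v=e^{\mu(t-v)}\,p_{\theta(t-v)}*\psi\qquad\mbox{for } 0\le v\le t,
\]
and fix $K$ so that $\varphi_0\ge4$ on $Q_0$. Then $\varphi_v\le C$ and $\|\varphi_v\|_1\le C\ell^2$. Moreover $\varphi$ is Lipschitz, with constant $C/\ell$ in space and $C/t$ in time.

Set $n=\lceil btL^{1/4}\rceil$ and $r=N^{1/2}/L^2$. A \emph{seed} now means $n$ occupied sites of a box, with mutual distances at least $r$. Seeds exist because $\ell^2/r^2\gg n$. Start from a seed $A\subset Q_0$ at time $-r^2$, and suppress all births until time $0$. This can only decrease the process. The estimates below are uniform in $A$.

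\noindent
{\bf Step 1. Correlation bounds.}
Each initial particle survives until time $0$ and moves $o(\ell)$, with probability $1-o(1)$. So $\langle\zeta_0,\varphi_0\rangle\ge3n$ with probability $1-o(1)$. Also $\E|\zeta_v|\le Cn$ for $v\le t$.

The separation of $A$ gives $\sum_{y\in A}p_u(x-y)\le Cr^{-2}$ for $u\ge r^2$. Apply the comparison inequality to $\prod_i\I(x_i\in A)$, and then use (\ref{supb}), to get
\begin{equation}\label{four}
\rho_k(x;v)\le C(L^4/N)^k\qquad\mbox{for } k\le4,\ 0\le v\le t .
\end{equation}
Duhamel's formula for $\rho_2$ and (\ref{lig}) give, for $u\ge1$,
\begin{equation}\label{W}
W(v,u):=\E\Big[\sum_{x\ne y\in\zeta_v}p_u(x-y)\Big]\le Cn\min\Big\{r^{-2},\frac n{u+v}\Big\}+Cbn\log\Big(1+\frac tu\Big).
\end{equation}
The first term comes from the initial pairs and the second from births.

\noindent
{\bf Step 2. The rate equation.}
The choice of $\varphi$ gives
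\[
\langle\zeta_t,\psi\rangle=\langle\zeta_0,\varphi_0\rangle+\mathcal M_t-\int_0^tZ_v\,dv,\qquad
Z_v=\frac b4\sum_x\sum_{y\sim x}\varphi_v(x)\zeta_v(x)\zeta_v(y)-h\langle\zeta_v,\varphi_v\rangle,
\]
where $\mathcal M$ is a martingale with $\E[\mathc M_t^2]\le Cn(bt+1)=o(n^2)$. We claim that $\int_0^tZ_v\,dv\le n$ with probability $1-o(1)$.

Let $s=t/\lceil L^{15}\rceil$ and $Y_j=\int_{js}^{(j+1)s}Z_v\,dv$. Expanding the square and using (\ref{four}) gives
\[
\E[Z_v^2]\le Cb^2\ell^4(L^4/N)^4+Ch^2\ell^4(L^4/N)^2\le CL^{14}(n/t)^2 .
\]
So $\sum_j(Y_j-\E[Y_j\mid\mathcal F_{js}])$ has second moment at most $CL^{14}n^2s/t=o(n^2)$.

To bound $\E[Y_j\mid\mathcal F_{js}]$ from above, restart the equation for $\rho_2$ at time $js$ and drop its negative terms. The growth factor $e^{2gs}$ is $1+o(1)$. By (\ref{lig}), the pairs already present at time $js$ contribute at most
\[
Cb\int_0^s\sum_{x\ne y\in\zeta_{js}}p_{1+2\theta u}(x-y)\,du .
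\]
By (\ref{W}), the expectation of this, summed over $j$, is at most $Cn(bn+b^2t)\log L$. This is $o(n)$, because $b^2t\le C/L$.

New pairs are created at time $v$, at each ordered pair of neighbours $(x,y)$, at rate $\frac b4(\rho_1(x;v)+\rho_1(y;v))$. Each site occurs in eight such ordered pairs. Except with probability $O(N^{-10})$, a particle moves at most $s^{1/2}L$ in time $s$, and over such a displacement $\varphi$ changes by $o(1)$. So the new pairs contribute at most
\[
(1+o(1))\,\frac{b^2}2\,\Gamma(s)\int_{js}^{(j+1)s}\E\big[\langle\zeta_v,\varphi_v\rangle+o(1)|\zeta_v|\ \big|\ \mathcal F_{js}\big]\,dv .
\]
By (\ref{adj}), $\frac12b^2\Gamma(s)=(1+o(1))h$. So this contribution cancels the second term of $Z$, up to an error whose mean, summed over $j$, is $o(htn)=o(n)$. The claim follows.

Consequently, with probability $1-o(1)$, there are at least $\frac74n$ particles in $Q_1$ at time $t$. By symmetry the same holds for $Q_{-1}$.

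\noindent
{\bf Step 3. Percolation.}
Since $\I(|z|<r)\le Cr^2p_{r^2}(z)$, the mean number of pairs at distance less than $r$ at time $t$ is at most $Cr^2W(t,r^2)=O(n/L^3)$. Delete the members of these pairs. With probability $1-o(1)$, at least $\frac32n$ particles remain in each of $Q_{\pm1}$, with mutual distances at least $r$.

In the graphical construction, count the paths from $A$ that leave $[-M\ell,M\ell]^2$ and are alive at time $t$. Their mean number is at most $ne^{gt}$ times a random walk exit probability. For fixed $M$ and large $N$, this is at most $Cne^{-M^2/C}$. By Markov's inequality, the paths that stay in this box produce seeds in both $Q_{\pm1}$, except with probability $Ce^{-M^2/C}+o(1)$.

Choose $M$ and then $N$ so large that this is at most $\eta_0^{2M+1}$. The event depends only on the seed and on the Poisson marks that touch the box. So Lemma \ref{perc} applies as in Section \ref{s22}, with time steps of length $t+r^2$. The process survives from a seed and hence, by additivity, from a single particle. \qed

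\end{document}
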